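\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
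\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Homological stability and mixing for torus orbits over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study orbits of non-maximal tori in products of general linear groups over a function field. These are the families of bundles $\pi_*(V\otimes L)$, where $\pi$ is a cover of curves, $V$ is fixed, and $L$ is a varying line bundle. Over a large fixed finite field, we prove that they equidistribute with a power saving whenever the evident obstructions have complexity at least a power of the discriminant. In this range, we obtain the mixing property conjectured by Michel--Venkatesh for extensions of every degree and for any number of shifts.
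\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ideal classes of a field extension of degree $n$ give a finite set of lattices of rank $n$, which is the image of an orbit of an adelic torus. Duke \cite{Duke} proved that these sets equidistribute for quadratic fields, and Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV2} proved the same for totally real cubic fields. Recent preprints \cite{OAI} treat totally real fields of prime degree, and primitive ones of degree $4$ and $6$. See Saettone \cite{Sae} for quadratic function fields. In all of these results the torus is maximal.

This paper concerns tori of smaller rank. The basic example is the mixing conjecture of Michel--Venkatesh \cite[Conjecture 2]{MV}. It predicts that an ideal class and its translate by a fixed class become independent when the least norm of an ideal in the fixed class grows. Over $\mathbb{Q}$, it was proved under auxiliary hypotheses by Khayutin \cite{Kh} and Blomer--Brumley--Khayutin \cite{BBK}; see also the recent preprint of Kim \cite{Kim}. Over $\Fq(t)$ with $q$ large, it is a theorem of Shende--Tsimerman \cite{ST} and Sawin \cite{Sawin}. These results concern two translates in a quadratic extension. Shende--Tsimerman \cite[Section 1]{ST} state a general equidistribution conjecture, and single out tori of low rank as a case that neither ergodic theory nor period formulas could treat. We address this case for the tori $\mathrm{Res}_{K/F}\Gm$ acting on $K$-vector spaces of any dimension.

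Let $\pi\colon C\to X$ be a morphism of degree $n\geq2$ between smooth projective geometrically connected curves over a finite field $\Fq$ of characteristic $p$. Write $g$ and $g_X$ for their genera. Let $V_1,\dots,V_r$ be vector bundles on $C$ of ranks $m_1,\dots,m_r$, and put $N=n\sum m_i$. We assume throughout that
\begin{equation}\tag{H}
p>N,\quad\text{and either all }m_i=1,\text{ or else }n\geq3\text{ and }p\geq p_0(N),
\end{equation}
where $p_0(N)$ is the constant of Lemma \ref{classification}.

Let $J$ be the Jacobian of $C$ and let $P$ be the kernel of the norm $\Nm\colon J\to\Pic^0_X$. Let $\cB_i$ be the stack of bundles of rank $nm_i$ on $X$ whose determinant has the same class as $\det\pi_*V_i$, and let $\cB=\prod\cB_i$. A Poincar\'e bundle defines a morphism
$$\varpi\colon P\longrightarrow\cB,\qquad L\longmapsto\big(\pi_*(V_1\otimes L),\dots,\pi_*(V_r\otimes L)\big).$$
We compare two probability measures on the isomorphism classes in $\cB(\Fq)$. The first, $\nu_P$, is the image of the uniform measure on $P(\Fq)$. The second, $\nu_\cB$, gives a tuple $\bE=(E_1,\dots,E_r)$ mass proportional to $1/|\Aut\bE|$. It is the image of Haar measure, and under it the $E_i$ are independent.

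The following invariant measures the obstructions to equidistribution.

\begin{definition}\label{tau}
The \emph{complexity} $\tau$ is the least integer $t\geq0$ for which one of the following exists over $\overline{\mathbb{F}}_q$.
\begin{enumerate}
\item[(i)] A factorization $C\to C'\to X$ with $\deg(C'/X)>1$ and $g(C')\leq t$.
\item[(ii)] A subbundle $0\neq V'\subsetneq V_i$ of slope $\mu(V')\geq\mu(V_i)-t$.
\item[(iii)] A line bundle $M$ on $X$ with $\mu(V_j\otimes\pi^*M)\leq\mu(V_i)+t$, and a nonzero map $V_i\to V_j\otimes\pi^*M$, which is required to have trace zero if $i=j$.
\end{enumerate}
\end{definition}

Taking $C'=C$ shows that $\tau\leq g$. We can now state the main result.

\begin{theorem}\label{main}
Let $\epsilon>0$. There are constants $A=A(N)$ and $q_0=q_0(N,\epsilon)$ such that, if $q\geq q_0$ and $\tau\geq\epsilon g$, then
$$\sum_{\bE}\big|\nu_P(\bE)-\nu_\cB(\bE)\big|\leq q^{A(g_X+1)-\tau/A}.$$
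\end{theorem}

The torus is maximal only when $r=m_1=1$, and our interest is in the other cases. When the $V_i$ are line bundles, we obtain mixing of every order in every degree. Call $\pi$ \emph{primitive} if over $\overline{\mathbb{F}}_q$ there is no curve strictly between $C$ and $X$. For a line bundle $M$ on $C$, let $\|M\|$ be the least degree of an effective divisor in the coset $M\otimes\pi^*\Pic(X)$.

\begin{corollary}\label{mixing}
Fix $n$, $r$ and $\epsilon>0$. Let $q$ be sufficiently large, with $p>nr$, and fix $X$. There is $c>0$ with the following property. Suppose that $\pi$ is primitive and that $V_1,\dots,V_r$ are line bundles with $\|V_j\otimes V_i^{-1}\|\geq\epsilon g$ for all $i\neq j$. Then $\sum_\bE|\nu_P(\bE)-\nu_\cB(\bE)|\ll q^{-cg}$.
\end{corollary}

Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV1,ELMV2} also ask about single orbits whose volume is an arbitrarily small power of the discriminant. Mixing shows that almost all such orbits in any given packet equidistribute.

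\begin{corollary}\label{thin}
Fix $n$ and $\epsilon>0$. Let $q$ be sufficiently large, with $p>2n$, and fix $X$. There is $c>0$ with the following property. Suppose that $\pi$ is primitive, that $r=m_1=1$, and that $\Gamma\subseteq P(\Fq)$ is a subgroup of order at least $q^{\epsilon g}$. Let $\nu_L$ be the image under $\varpi$ of the uniform measure on the coset $L\Gamma$. Then
$$\frac{1}{|P(\Fq)|}\sum_{L\in P(\Fq)}\ \sum_E\big|\nu_L(E)-\nu_\cB(E)\big|\ll q^{-cg}.$$
\end{corollary}

These results fall short of the full conjectures. They require (H) and large $q$, they do not include level structures, and they say nothing when $\tau$ tends to infinity more slowly than every multiple of $g$. The range $\tau\geq\epsilon g$ corresponds to the one for which Shende--Tsimerman needed geometry in place of ergodic theory.

We deduce Theorem \ref{main} from a stability theorem for the fibers of $\varpi$. Let $Z_\bE$ be the scheme of line bundles $L\in P$ equipped with isomorphisms $\pi_*(V_i\otimes L)\cong E_i$. Its expected dimension is $D=\dim P-\dim\cB$. Write $\lambda(E)=\mu_{\max}(E)-\mu_{\min}(E)$ for the spread of the Harder--Narasimhan slopes of $E$, and put $\lambda(\bE)=\max_i\lambda(E_i)$.

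\begin{theorem}\label{stability}
There is a constant $A=A(N)$ with the following property. Let $h$ be an integer with $g_X<h\leq\tau/A$, and let $\bE,\bE'\in\cB(\Fq)$ have $\lambda\leq h$. Then there are Frobenius-equivariant isomorphisms of geometric cohomology groups
$$H^j_c(Z_\bE;\Ql)\cong H^j_c(Z_{\bE'};\Ql)\qquad\text{for all }j>2D-h.$$
\end{theorem}

\medskip
\noindent\textbf{Proof overview.}
As in Ellenberg--Venkatesh--Westerland \cite{EVW} and Shende--Tsimerman \cite{ST}, we combine a linear stable range with an exponential bound on Betti numbers. We first show that $\varpi$ is smooth outside codimension proportional to $\tau$. If this failed, the torus would lie in a proper Lie subalgebra of small height, and such subalgebras give the structures in Definition \ref{tau}. Next we join $\bE$ to $\bE'$ by affine lines in $\cB$. The change in the cohomology of the fiber along a line is computed by a complex of sheaves on $J$. By Artin vanishing, the low-degree cohomology of this complex is detected on any translate of a symmetric power of $C$. We choose a translate lying deep in the cusp of $\cB$. There the stalks are computed by spaces of flags, whose stability follows from inclusion--exclusion.

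\section{Notation and geometric setup}

In this section, we fix conventions and collect some standard facts about vector bundles on curves.

\begin{convention}
Geometric statements are made over $k=\overline{\mathbb{F}}_q$, and cohomology has coefficients in $\Ql$ with $\ell\neq p$. Put $b=g_X+1$. Constants implied by $O(\cdot)$, and constants named $A$, $B$ or $R$ (with or without decorations), depend only on $N$. Every vector bundle on a curve below has rank $O(1)$. We write $\Bun_a$ for the stack of bundles of rank $a$ on $X$.

Twisting $V_i$ by a line bundle pulled back from $X$ affects neither $\tau$ nor our theorems. Since $X$ has a divisor of degree one, we may and do assume that $0\leq\mu(\pi_*V_i)<1$.
\end{convention}

\begin{notation}
Let $F=k(X)$ and $K=k(C)$. Since $p>n$, the extension $K/F$ is separable, and the trace splits $\cA=\pi_*\cO_C$ as $\cO_X\oplus\cA_0$. Let $K_0$ be the generic fiber of $\cA_0$. Comparing Euler characteristics gives
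\begin{equation}\label{slopes}
n\big(\mu(\pi_*V)+1-g_X\big)=\mu(V)+1-g
\end{equation}
for every bundle $V$ on $C$. In particular, $\deg\cA_0=-g+O(b)$. The group $P$ is smooth with tangent space $H^1(\cA_0)$, and $J=P\cdot\pi^*\Pic^0_X$. We have $\dim\cB=O(b)$ and $D=g+O(b)$.
\end{notation}

\begin{definition}
A bundle has \emph{size at most $H$} if its Harder--Narasimhan slopes lie in $[-H,H]$. A subspace of the generic fiber of a bundle of size $O(H)$ is \emph{small} (at scale $H$) if the corresponding subbundle has degree at least $-O(H)$.
\end{definition}

\begin{lemma}\label{size}
Let $H\geq b$. Bundles of size $O(H)$ are generated by line bundles of degree $O(H)$. They are closed under duals, extensions and tensor products. A small subbundle and the quotient by it have size $O(H)$. The kernel and the image of a map between bundles of size $O(H)$ are small.
\end{lemma}

\begin{proof}
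By Serre duality, a bundle with $\mu_{\min}>2g_X-1$ is globally generated. This gives the first claim. Applied to the factors of a tensor product and to their duals, it bounds the slopes of the product. Duals and extensions are immediate. A subbundle has $\mu_{\max}\leq O(H)$ and a quotient has $\mu_{\min}\geq-O(H)$, so either has size $O(H)$ once its degree is $O(H)$. Finally, the image of a map is both a quotient and a subsheaf of bundles of size $O(H)$. It therefore has degree $O(H)$, and so does the kernel.
\end{proof}

Thus any subspace obtained from small subspaces by boundedly many operations of multilinear algebra is small. We will apply this to centralizers, normalizers and generated subalgebras.

\begin{lemma}\label{bun}
Fix a rank $a$.
\begin{enumerate}
\item[(a)] The locus $\lambda>h$ has codimension at least $h/a-O(1)$ in $\Bun_a$.
\item[(b)] The sum of $1/|\Aut E|$ over the bundles over $\Fq$ with a given determinant lies between $q^{-O(1)}$ and $q^{O(b)}$. Those with $\lambda(E)>h$ contribute at most $q^{O(b)-h/a}$.
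\item[(c)] For $H\geq2$, there are at most $H^{O(1)}q^{O(b)}$ bundles over $\Fq$ of size at most $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda(E)>h$, then $E$ has a subbundle $E'$ with $\mu(E')-\mu(E/E')>h/a$. The stack of pairs $E'\subset E$ has dimension $\dim\Bun_a+\chi(\sHom(E',E/E'))$, which gives (a).

By Siegel's formula \cite{HN}, the sum in (b) equals $(q-1)^{-1}q^{(a^2-1)(g_X-1)}\zeta_X(2)\cdots\zeta_X(a)$, which is at most $q^{O(b)}$. A sum of line bundles of nearly equal degrees gives the lower bound. The extensions of $E''$ by $E'$ have total mass $q^{-\chi(\sHom(E'',E'))}/(|\Aut E'||\Aut E''|)$. Summing over the possible $E'$ and $E''$ gives the last claim in (b).

The Harder--Narasimhan filtration splits at every gap larger than $2g_X-2$. Hence every bundle is a sum of bundles with $\lambda=O(b)$. Such a summand has at most $q^{O(b)}$ automorphisms, so by (b) there are at most $q^{O(b)}$ of them in each degree. This gives (c).
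\end{proof}

\begin{lemma}\label{lines}
Let $h\geq b$. Let $E$ and $E'$ be bundles over $\Fq$ of size $O(h)$ with the same rank and determinant. Then they are joined by a chain of families over $\mathbb{A}^1_{\Fq}$, meeting at rational points, which have constant determinant and whose geometric fibers have size $O(h)$.
\end{lemma}

\begin{proof}
By Lemma \ref{size}, $E$ has a filtration over $\Fq$ whose quotients are line bundles $M_1,\dots,M_a$ of degree $O(h)$. Scaling extension classes joins $E$ to $\bigoplus M_i$.

Fix a line bundle $M$ of degree $-Bh$, with $B$ large. By the Riemann hypothesis for the unramified abelian $L$-functions of $X$, every divisor class of degree at least a suitable multiple of $b$ contains two distinct closed points. Hence $M_1\otimes M^{-1}$ and $M_2\otimes M^{-1}$ have sections with no common zero. These exhibit $M_1\oplus M_2$ as an extension of $M_1\otimes M_2\otimes M^{-1}$ by $M$, which we join to the split extension. Repeating this with $M_3,\dots,M_a$ joins $E$ to $M^{\oplus(a-1)}\oplus(\det E\otimes M^{1-a})$. The same applies to $E'$.
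\end{proof}

\section{Small subalgebras containing the torus}

The goal of this section is to show that the structures in Definition \ref{tau} account for all proper Lie subalgebras of small height that contain the torus.

\begin{notation}
For $L\in J(k)$, put $E_i=\pi_*(V_i\otimes L)$, and let $W_i$ be its generic fiber. Let $\cG=\cG_L=\bigoplus_i\fsl(E_i)$, with generic fiber $\fg$. The form $\sum_i\tr(x_iy_i)$ identifies $\cG$ with its dual. The action of $\cA$ embeds $\cA_0$ in $\cG$. The image is a subbundle, because $\cA$ is integrally closed.
\end{notation}

The next lemma is needed only when some $m_i>1$.

\begin{lemma}\label{classification}
There is $p_0(N)$ such that the following holds over algebraically closed fields of characteristic $p\geq p_0(N)$. Let $\dim W\leq N$, and let $\fh\subseteq\fsl(W)$ be a Lie subalgebra acting irreducibly. Suppose that the span of $\fh$ and $1$ contains $n\geq3$ orthogonal idempotents of equal rank with sum $1$. Then $\fh$ is a direct sum of simple ideals. Moreover, there is a decomposition $W=W'\otimes W''$ such that $\fsl(W')$ is one of these ideals and the idempotents lie in $\End(W')$.
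\end{lemma}

\begin{proof}
For fixed $N$ this is a first-order statement, so it suffices to prove it in characteristic zero. There $\fh$ is semisimple, and $W$ is a tensor product of irreducible representations of its simple ideals. A semisimple element with exactly two eigenvalues lies in a single simple ideal. Nonzero idempotents acting on different tensor factors are not orthogonal. Hence all the idempotents come from one simple ideal $\fs$, acting on one factor $W'$.

The irreducible representations of simple Lie algebras in which some semisimple element has exactly two eigenvalues are classified; see Deligne \cite[Section 1.3]{Del} or Serre \cite[Section 3]{Serre}. There are three possibilities:
\begin{itemize}
\item $\fs=\fsl(W')$;
\item the two eigenvalues have the same multiplicity;
\item $\fs=\fsl(U)$ and $W'=\bigwedge^jU$ with $1<j<\dim U-1$, and the element is a linear combination of $1$ and a projector of rank one on $U$.
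\end{itemize}
The second is excluded because $n\geq3$. In the third, choose a basis of $U$ that diagonalizes the commuting projectors. Each idempotent then selects the $j$-element subsets of the basis that contain, or that omit, one given vector. Two such idempotents are orthogonal only if their sum is $1$, which again contradicts $n\geq3$.
\end{proof}

\begin{proposition}\label{subalgebra}
Let $H\geq b$, and suppose that the $E_i$ have size $O(H)$. If $K_0$ is contained in a proper Lie subalgebra $\fh\subset\fg$ that is small at scale $H$, then $\tau=O(H)$.
\end{proposition}

\begin{proof}
We assume that $\tau/H$ is larger than a suitable constant, and show that $\fh=\fg$.

\smallskip\noindent\textbf{Step 1: A small associative algebra $\mathcal{R}$ with $K\subseteq\mathcal{R}\subseteq\End_F(W_i)$ equals $\End_F(W_i)$.}

Since $p>N$, the radical of $\mathcal{R}$ is the kernel of the trace form of $W_i$, so it is small. If it is nonzero, then $\mathrm{rad}(\mathcal{R})W_i$ is a small proper nonzero $K$-subspace of $W_i$. The corresponding subbundle is $\pi_*(V'\otimes L)$ for some $V'\subset V_i$. By \eqref{slopes}, this gives a structure of type (ii) with $t=O(H)$.

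So $\mathcal{R}$ is semisimple. If it is proper, the double centralizer theorem shows that its centralizer $\mathcal{R}'\subseteq\End_K(W_i)$ is larger than $F$. This centralizer is small. If $\mathcal{R}'\subseteq K$, it is the function field of an intermediate curve $C'$, and the corresponding subbundle of $\sEnd(E_i)$ is the direct image of $\cO_{C'}$. Its degree is $-g(C')+O(b)$, so we get a structure of type (i). Otherwise, by Lemma \ref{size}, $\mathcal{R}'$ contains a small line that is not contained in $K$. This line is a non-scalar map $V_i\to V_i\otimes\pi^*M$ with $\deg M=O(H)$, and its trace-free part is a structure of type (iii).

\smallskip\noindent\textbf{Step 2: The projection $\fh_i$ of $\fh$ to $\fsl(W_i)$ is all of $\fsl(W_i)$.}

Over $\overline{F}$, the algebra $K$ is spanned by $n$ orthogonal idempotents of rank $m_i$. Suppose first that $m_i=1$. Then $\fh_i+F$ is a Lie algebra containing the diagonal matrices. As $p$ is odd, it is spanned over $\overline F$ by matrix units, so it is closed under multiplication. Step 1 applies.

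In general, Step 1 applied to the algebra generated by $\fh_i$ shows that $\fh_i$ is absolutely irreducible. Let $\fs$ be the ideal of $\fh_i$ generated by $K_0$. By Lemma \ref{classification}, $\fs$ is a direct factor of $\fh_i$ and $\fs+F$ is an associative algebra. By Step 1, it suffices to show that $\fs$ is small.

The algebra $\mathcal{Z}=\End_{\fh_i}(\fh_i)$ is small and \'etale, and it contains the projector $e$ onto $\fs$. The corresponding bundle $\overline{\mathcal{Z}}$ is a sheaf of orders. Since $e$ is integral, $x\mapsto\tr_{\mathcal{Z}/F}(ex)$ is a nonzero global section of $\overline{\mathcal{Z}}^\vee$, so it spans a small line. The line $Fe$ is its preimage under the trace map $\overline{\mathcal{Z}}\to\overline{\mathcal{Z}}^\vee$. Hence $Fe$ is small, and so is $\fs=e\fh_i$.

\smallskip\noindent\textbf{Step 3: $\fh=\fg$.}

The algebras $\fsl(W_i)$ are simple. If $\fh$ is proper, Goursat's lemma gives $i\neq j$ such that the image of $\fh$ in $\fsl(W_i)\oplus\fsl(W_j)$ is the graph of an isomorphism. Over $\overline F$, the $\fh$-module $W_j$ is then isomorphic to $W_i$ or to $W_i^\vee$. If $n\geq3$, the weights of $K_0$ rule out the second option. If $n=2$, then $\dim W_i=2$ by (H), and the two options coincide. Thus $\Hom_\fh(W_i,W_j)$ is a small line consisting of $K$-linear maps. This is a structure of type (iii) with $t=O(H)$.
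\end{proof}

\section{Smoothness of the pushforward map}

In this section, we show that $\varpi$ is smooth outside a locus of large codimension. We then use this to place a symmetric power of $C$ deep in the cusp.

\begin{lemma}\label{unstable}
Suppose that $\tau>0$. The locus of $L\in J$ with $\lambda(\pi_*(V_i\otimes L))>h$ has codimension at least $h/N-O(b)$. In particular, $\pi_*(V_i\otimes L)$ always has size $O(g+b)$.
\end{lemma}

\begin{proof}
Each component of this closed locus has a smooth dense open subset $U$ over which the Harder--Narasimhan filtration exists in families. Let $L\in U$ and $E=\pi_*(V_i\otimes L)$. Some step $E'$ of the filtration satisfies $\mu_{\min}(E')-\mu_{\max}(E/E')>h/N$. The tangent space of $U$ lies in the kernel of
$$H^1(\cA)\longrightarrow H^1\big(\sHom(E',E/E')\big).$$
Since $V_i$ is stable, $E'$ is not an $\cA$-submodule. Hence the map $E'\otimes(E/E')^\vee\to\cA^\vee$ is nonzero. Its source is generated by line bundles of degree at least $h/N-O(b)$, so one such line bundle $M$ injects into $\cA^\vee$ through it. By Serre duality, the displayed map has rank at least $h^0(M\otimes\omega_X)\geq h/N-O(b)$.
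\end{proof}

\begin{notation}
Let $J^\circ\subseteq J$ be the open set on which $H^1(\cG_L/\cA_0)=0$. It is defined over $\Fq$ and is invariant under $\pi^*\Pic^0_X$. The differential of $\varpi$ is the map $H^1(\cA_0)\to H^1(\cG_L)$, so $P^\circ=P\cap J^\circ$ is the smooth locus of $\varpi$.
\end{notation}

\begin{proposition}\label{smooth}
There is a constant $A$ such that $J\setminus J^\circ$ has codimension at least $h$ whenever $b\leq h\leq\tau/A$.
\end{proposition}

\begin{proof}
By Lemma \ref{unstable}, we may discard the locus $\lambda>H_0$, where $H_0\geq2b$ is a suitable constant multiple of $h$. Since $\dim\cB=O(b)$ and $\dim J/P=g_X$, it suffices to prove the following for any given constant $B$. If $\lambda(\bE)\leq H_0$, then the set $\Sigma\subseteq Z_\bE$ of points lying over $P\setminus P^\circ$ has dimension at most $g-BH_0$.

Fix $\bE$, so that $\cG$ is fixed. A point $z\in Z_\bE$ gives an embedding $\iota_z\colon\cA_0\to\cG$. A first-order deformation of $z$ consists of a \v{C}ech cocycle $(a_{uv})$ in $\cA_0$ and a cochain $(\xi_u)$ in $\bigoplus\sEnd(E_i)$ with $\xi_u-\xi_v=a_{uv}$, up to cochains in $\cA_0$. Thus
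$$T_zZ_\bE=H^0(\cG/\cA_0)\oplus k^r,$$
and a section $\xi$ changes $\iota_z(a)$ by $[\xi,\iota_z(a)]$.

Choose a large constant $R'$, and then a constant $R$ that is large in terms of $R'$. Put $H_j=R^jH_0$. Let $Y_j(z)\subseteq\fg$ be the span of the line subbundles of $\iota_z(\cA_0)^\perp$ of degree at least $-H_j$. The corresponding subbundle has degree at least $-N^2H_j$. If $z\in\Sigma$, Serre duality gives a nonzero map $\omega_X^{-1}\to\iota_z(\cA_0)^\perp$, so $Y_0(z)\neq0$. Hence there is $j\leq N^2$ with
$$0\neq Y_j(z)=Y_{j+1}(z).$$
Call this subspace $Y$, and let $Z^Y\subseteq Z_\bE$ be the closed subscheme on which $\iota(\cA_0)\perp Y$.

A vector $\xi$ tangent to $Z^Y$ at $z$ satisfies $\tr(y[\xi,a])=0$ for all $y\in Y$ and $a\in K_0$. That is, $\xi\perp[K_0,Y]$. Let $\mathcal{N}\subseteq\cG/\cA_0$ be the subbundle generically generated by all sections with this property. We can write $\mathcal{N}=\mathcal{Y}^\perp/\cA_0$ for a subbundle $\mathcal{Y}\subseteq\cA_0^\perp$ whose generic fiber contains $[K_0,Y]$. The bundle $\mathcal{N}$ contains a trivial subsheaf of full rank, so $h^0(\mathcal{N})\leq\deg\mathcal{N}+O(1)$. Therefore
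\begin{equation}\label{tangent}
\dim_zZ^Y\leq\deg\mathcal{Y}-\deg\cA_0+O(1)=g+\deg\mathcal{Y}+O(b).
\end{equation}

We claim that $\deg\mathcal{Y}<-R'H_j$. If not, Lemma \ref{size} and the choice of $R$ show that $\mathcal{Y}$ is generated by line bundles of degree at least $-H_{j+1}$. Then $[K_0,Y]\subseteq Y_{j+1}(z)=Y$. The normalizer of $Y$ is a Lie subalgebra containing $K_0$, and it is small at scale $H_j$. If $A$ is large in terms of $R$, Proposition \ref{subalgebra} shows that this normalizer is $\fg$. So $Y$ is a nonzero ideal, and contains some $\fsl(W_i)$. This is impossible, since $Y\perp K_0$ and $K_0$ acts faithfully on $W_i$. The claim follows.

By Lemma \ref{size}, the scheme of subbundles of $\cG$ of degree at least $-N^2H_j$ has tangent spaces of dimension $O(H_j)$. The implied constant does not depend on $R$ or $R'$. Over this scheme, consider the pairs $(Y,z)$ with $z\in Z^Y$ and $\dim_zZ^Y\leq g-R'H_j+O(b)$. They form a scheme of dimension at most $g-(R'-O(1))H_j$. By \eqref{tangent} and the claim, the images of these schemes for $j\leq N^2$ cover $\Sigma$. Taking $R'$ large completes the proof.
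\end{proof}

\begin{definition}
A bundle on $X$ is \emph{$d$-deep} if it is a direct sum of line bundles whose degrees differ pairwise by at least $d$.
\end{definition}

Fix a point $c_0\in C(k)$, and write $C^{(d)}$ for the variety of effective divisors of degree $d$ on $C$.

\begin{proposition}\label{deep}
There is a constant $A$ with the following property. Let $2b\leq d\leq\tau/A$, and fix an index $i$. There is $L_0\in J(k)$ such that, for every $T\in C^{(d)}$, the line bundle $L=L_0(T-dc_0)$ lies in $J^\circ$ and $\pi_*(V_i\otimes L)$ is $d$-deep.
\end{proposition}

\begin{proof}
Choose a $(2N+1)d$-deep bundle $E_0\in\cB_i(k)$ of size $O(d)$. Choose a large constant $B$, and then $B'$ large in terms of $B$. By Proposition \ref{smooth}, we may assume that $J\setminus J^\circ$ has codimension at least $B'd$. We may also assume that $g\geq B'd$, as $g\geq\tau$. The image $\mathcal{U}$ of $P^\circ$ in $\cB_i$ is open. We first show that it contains $E_0$.

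By Mukai--Sakai \cite{MS}, a bundle $V$ of rank $m$ on $C$ has a line subbundle of degree at least $(\deg V-(m-1)g)/m$. So the locus $\{L\in J:h^0(V\otimes L)>0\}$ is nonempty when $m-g\leq\chi(V)\leq0$. Being determinantal, it then has codimension at most $1-\chi(V)$. Apply this to $V=V_i\otimes\pi^*M^{-1}$ with $\deg M=Bd$, for which $\chi(V)=-nm_iBd+O(b)$. The locus meets $J^\circ$. After translating by $\pi^*\Pic^0_X$, we find that $\mathcal{U}$ contains an extension
$$0\to M'\to E\to Q\to0$$
in which $M'$ is a line bundle of degree at least $Bd$.

The stack of such extensions with fixed $\deg M'$ and $\det E$ is irreducible. We may therefore assume in addition that $\lambda(Q)\leq1$. The extension then splits, so $M'\oplus Q\in\mathcal{U}$. By openness, $\mathcal{U}$ contains every extension $0\to Q\to E'\to M'\to0$. The slopes of $Q$ are at most $-Bd/N+O(1)$, so $\sHom(Q,E_0)$ is globally generated. The non-injective linear maps $k^{a-1}\to k^a$ have codimension two, so a general map $Q\to E_0$ is injective on every fiber. Its cokernel is $M'$, by comparing determinants. Hence $E_0\in\mathcal{U}$.

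The point $E_0$ has codimension at most $h^1(\sEnd E_0)=O(d)$ in $\cB_i$. By smoothness, the $L_0\in P^\circ$ with $\pi_*(V_i\otimes L_0)\cong E_0$ form a set of dimension at least $g-O(d)$. The $L_0$ for which some $L_0(T-dc_0)$ lies outside $J^\circ$ form a set of dimension at most $g-B'd+d$. Choose $L_0$ in the first set and not in the second.

Let $L=L_0(T-dc_0)$. Both $E_0$ and $\pi_*(V_i\otimes L)$ have colength $m_id\leq Nd$ in $\pi_*(V_i\otimes L_0(T))$. The Harder--Narasimhan flag of $E_0$ therefore induces a flag in $\pi_*(V_i\otimes L)$ whose successive degrees decrease by at least $d$. Since $d>2g_X-2$, this flag splits.
\end{proof}

\section{Stability for spaces of flags}

In this section, we show that the space of very negative flags in a bundle has cohomology independent of the bundle in a linear range. We then translate this into a vanishing statement for stalks at deep bundles. All base schemes in this section are smooth and connected over $k$.

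\begin{definition}
A sheaf is \emph{unipotent} if it is an iterated extension of copies of $\Ql$. A complex is \emph{unipotent above $j$} if its cohomology sheaves in degrees greater than $j$ are unipotent. A morphism $f$ is \emph{$(e,\delta)$-stable} if its fibers have dimension at most $e$ and $Rf_!\Ql$ is unipotent above $2e-\delta$.
\end{definition}

\begin{lemma}\label{formal}
Let $\delta\geq1$.
\begin{enumerate}
\item[(a)] An iterated extension of complexes that are unipotent above $j$ is unipotent above $j+1$.
\item[(b)] If $f$ is $(e,\delta)$-stable and $f'$ is $(e',\delta)$-stable, then $f'\circ f$ is $(e+e',\delta-1)$-stable.
\item[(c)] Removing from the source a closed subset whose fibers have dimension at most $e-\delta$ does not change whether a morphism is $(e,\delta)$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
Unipotent sheaves are closed under kernels, cokernels and extensions. Consider a triangle $\cK'\to\cK\to\cK''$, with $\cK'$ unipotent above $j+1$ and $\cK''$ unipotent above $j$. The long exact sequence shows that $\cK$ is unipotent above $j+1$. This gives (a) by induction.

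For (b), the complex $Rf_!\Ql$ is an iterated extension of a complex in degrees at most $2e-\delta$ and of complexes $\Ql[-a]$ with $a\leq2e$. The functor $Rf'_!$ takes each of these to a complex that is unipotent above $2e+2e'-\delta$. Now apply (a). Part (c) follows from the excision sequence.
\end{proof}

The next lemma is a form of Segal's stability theorem \cite{Segal}. The proof is the usual inclusion--exclusion argument; compare Das--Howe \cite{DH}.

\begin{lemma}\label{sections}
Let $\mathcal{W}$ be a family over $S$ of bundles of rank $a\geq2$ and Euler characteristic $e$. Suppose that $H^1(\mathcal{W}_s(-T))=0$ for every $s$ and every effective divisor $T$ of degree at most $\delta$. Then the scheme of nowhere vanishing sections of $\mathcal{W}$ is $(e,\delta-1)$-stable over $S$.
\end{lemma}

\begin{proof}
Let $\mathcal{V}_t$ be the scheme of tuples $(v,x_1,\dots,x_t)$, where $v$ is a nonzero section that vanishes on the divisor $\sum x_i$. It is finite over $\mathcal{V}_0$. Let $\cK_t$ be the summand of the direct image of $\Ql$ on which the symmetric group acts by the sign. Its stalk at $v$ is the $t$-th exterior power of the space of functions on the zero set of $v$. Hence the alternating sums of pullbacks make $\cK_0\to\cK_1\to\cdots$ a resolution of the extension by zero of $\Ql$ from the nowhere vanishing locus.

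For $t\leq\delta$, the scheme $\mathcal{V}_t$ is the complement of the zero section in a vector bundle of rank $e-at$ over $S\times X^t$. In particular, $e\geq2\delta$. For $t<\delta$, the compactly supported direct image of $\cK_t[-t]$ on $S$ is therefore unipotent above $3t+1\leq2e-\delta$. The rest of the resolution is quasi-isomorphic to a subsheaf of $\cK_\delta$ placed in degree $\delta$. Its support has fibers of dimension at most $e-\delta$, so its direct image lies in degrees at most $2e-\delta$. We conclude by Lemma \ref{formal}(a).
\end{proof}

Let $\mathbf{d}=(d_1,\dots,d_a)$ be integers with $d_{i+1}-d_i>2g_X-2$. Consider the stack of flags $0=E^0\subset E^1\subset\dots\subset E^a$ with $E^i/E^{i-1}$ a line bundle of degree $d_i$. It is smooth over $\Bun_a$ of relative dimension $\sum_{i<j}(d_j-d_i+1-g_X)$, because line bundles of degree $d_j-d_i$ have no $H^1$ for $i<j$. Put
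$$e(\mathbf{d})=g_X+\sum_{i\leq j}(d_j-d_i+1-g_X).$$

\begin{proposition}\label{flags}
For each $a\leq N$ there is a constant $B_a$ with the following property. Let $h\geq b$, and let $\cE$ be a family over $S$ of bundles of rank $a$ with $\lambda\leq h$. Let $\cM_1,\dots,\cM_a$ be families of line bundles of degrees $d_i$. Suppose that $d_{i+1}-d_i\geq B_ah$, and that $\bigotimes\cM_i\cong\det\cE$ locally on $S$. Let $\Fl$ be the scheme of flags in $\cE$ equipped with isomorphisms $E^i/E^{i-1}\cong\cM_i$. Then $\Fl\to S$ is $(e(\mathbf{d}),h)$-stable.
\end{proposition}

\begin{proof}
We use induction on $a$. For $a=1$, the scheme $\Fl$ is a $\Gm$-torsor.

Let $a\geq2$, and let $S'$ be the scheme of nowhere vanishing maps $\cM_1\to\cE$. Put $e_1=\chi(\cE_s\otimes\cM_{1,s}^{-1})$ and $e_2=e(d_2,\dots,d_a)$, so that $e_1+e_2=e(\mathbf{d})$. The slopes of $\cE\otimes\cM_1^{-1}$ are at least $B_ah/2-h$. By Lemma \ref{sections}, the map $S'\to S$ is $(e_1,h+1)$-stable if $B_a$ is large.

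Let $h'=Bh$ with $B$ large, and let $S''\subseteq S'$ be the open set on which $\lambda(\cE/\cM_1)\leq h'$. The stack of extensions of a bundle of rank $a-1$ by a line bundle, with the given degrees, is smooth over $\Bun_{a-1}$ and has dimension $e_1+O(b)$. The fiber $S'_s$ maps to this stack with fibers of dimension at most $\dim\Aut(\cE_s)+1=O(h)$. By Lemma \ref{bun}(a), the fibers of $S'\setminus S''$ over $S$ have dimension at most $e_1-h'/a+O(h)$. So $S''\to S$ is also $(e_1,h+1)$-stable.

If $B_a\geq BB_{a-1}$, the inductive hypothesis shows that $\Fl$ is $(e_2,h')$-stable over $S''$. By Lemma \ref{formal}(b), the part of $\Fl$ lying over $S''$ is $(e(\mathbf{d}),h)$-stable over $S$. By the smoothness noted before the proposition, every fiber of $\Fl\to S'$ has dimension at most $e_2+O(b)$. The remaining part of $\Fl$ therefore has fibers over $S$ of dimension at most $e(\mathbf{d})-h'/a+O(h)\leq e(\mathbf{d})-h$. Lemma \ref{formal}(c) completes the induction.
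\end{proof}

We pass from flags to stalks by the contraction principle (Springer \cite{Springer}; see also Braden \cite{Braden}). Suppose that an action of $\Gm$ on an affine $T$-scheme extends to the monoid $\mathbb{A}^1$, with $0$ acting as the retraction onto a section. Then the direct image on $T$ of an equivariant complex agrees with its restriction to the section. The use of such contractions on $\Bun_a$ follows Drinfeld--Gaitsgory \cite{DG}.

\begin{corollary}\label{stalk}
Let $h\geq b$ and $a=nm_i$. Let $u\colon S=\mathbb{A}^1\to\cB_i$ be a family with $\lambda\leq h$, and let $u_s$ be its restriction to a point $s\in S(k)$. At every $B_ah$-deep bundle, the stalk of the cone of $Ru_*\Ql\to Ru_{s*}\Ql$ lies in degrees at least $h-O(1)$.
\end{corollary}

\begin{proof}
Let $d_1<\dots<d_a$ be the degrees of the summands of the deep bundle. Let $T\subseteq\prod_j\Pic^{d_j}_X$ be the variety of tuples whose product is $\det\pi_*V_i$, and choose universal line bundles $\cM_j$ over it. Let $\widetilde T$ parametrize flagged bundles with isomorphisms $E^j/E^{j-1}\cong\cM_j$. Since $\Hom(\cM_j,E^{j-1})=0$, it is a tower of vector bundles over $T$. The map $\widetilde T\to\cB_i$ is smooth. Rescaling the isomorphisms by a suitable cocharacter gives an action of $\Gm$ that preserves this map and contracts $\widetilde T$ onto the section of split bundles.

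Put $\Fl_S=\widetilde T\times_{\cB_i}S$. It is smooth over $S$, and its fiber $\Fl_s$ has dimension $e+\dim T$, where $e=e(\mathbf{d})$. By smooth base change and the contraction principle, the stalk in question is a stalk of the cone of the restriction map
\begin{equation}\label{restriction}
R(\Fl_S\to T)_*\Ql\longrightarrow R(\Fl_s\to T)_*\Ql.
\end{equation}

Let $\cK=R(\Fl_S\to S\times T)_!\Ql$. Up to a shift and a twist, the Verdier dual of \eqref{restriction} is the Gysin map
$$\cK|_{\{s\}\times T}\longrightarrow R(S\times T\to T)_!\,\cK(1)[2].$$
This map is natural in $\cK$. It is an isomorphism for complexes with unipotent cohomology sheaves, since $S=\mathbb{A}^1$. By Proposition \ref{flags}, $\cK$ is unipotent above $2e-h$. So the cone of the Gysin map lies in degrees at most $2e-h+O(1)$. Duality on $T$ takes complexes in degrees at most $j$ to complexes in degrees at least $-j-2\dim T$. The shift is by $2e+2\dim T$, so the cone of \eqref{restriction} lies in degrees at least $h-O(1)$.
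\end{proof}

\section{Homological stability for the fibers}

The goal of this section is to prove Theorem \ref{stability}. We begin with a Lefschetz lemma. For constant coefficients, it is part of the classical stability of symmetric powers of a curve (Macdonald \cite{Mac}). We write ${}^pD^{\geq j}$ for the perverse $t$-structure of \cite{BBD}.

\begin{lemma}\label{lefschetz}
Let $\cK\in{}^pD^{\geq g-c}(J)$ and $L_0\in J(k)$. Define $\alpha_j\colon C^{(j)}\to J$ by $T\mapsto L_0(T-jc_0)$. For $d\leq2g$, the map
$$H^i(J;\cK)\longrightarrow H^i(C^{(d)};\alpha_d^*\cK)$$
is injective for $i\leq d-c$.
\end{lemma}

\begin{proof}
The map $\alpha_{2g}$ is a projective bundle of relative dimension $g$. So it is injective on cohomology, and $\alpha_{2g}^*\cK\in{}^pD^{\geq2g-c}$. Adding $c_0$ embeds $C^{(j-1)}$ in $C^{(j)}$ as a Cartier divisor, compatibly with the maps $\alpha_j$. Restriction to a Cartier divisor lowers perverse degrees by at most one \cite[4.1.10]{BBD}. Hence $\alpha_j^*\cK\in{}^pD^{\geq j-c}$ for all $j\leq2g$.

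The complement of $C^{(j-1)}$ is the affine variety $(C\setminus c_0)^{(j)}$. By Artin vanishing \cite[4.1.2]{BBD}, the compactly supported cohomology of $\alpha_j^*\cK$ on it vanishes in degrees less than $j-c$. So restriction from $C^{(j)}$ to $C^{(j-1)}$ is injective in those degrees. Apply this for $j=2g,\dots,d+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
We change one bundle $E_i$ at a time. By Lemma \ref{lines}, it suffices to compare the fibers over two rational points of a family $S=\mathbb{A}^1_{\Fq}\to\cB$ in which only the $i$-th bundle varies and all bundles have size $O(h)$. Let $Z^\circ_S=P^\circ\times_\cB S$, and let $Z^\circ_s$ be its fiber over $s\in S(\Fq)$. These are smooth of pure dimensions $D+1$ and $D$. Define a complex on $J$ by
$$\cK=\mathrm{Cone}\big(R(Z^\circ_S\to J)_*\Ql\longrightarrow R(Z^\circ_s\to J)_*\Ql\big).$$
The automorphism groups of the bundles in the family have dimension $O(h)$, so the two maps to $J$ have fibers of dimension $O(h)$. By \cite[4.2.4]{BBD}, we have $\cK\in{}^pD^{\geq g-c}(J)$ with $c=O(h)$.

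Let $h_1$ be a large constant multiple of $h$, and let $d$ be a large constant multiple of $h_1$. If $A$ is large, Proposition \ref{deep} provides $L_0$ for this $d$ and $i$. Consider a point $L$ in the image of $\alpha_d$. If $L\notin P$, then $\cK_L=0$. Otherwise $L\in P^\circ$. By smooth base change and the K\"unneth formula, $\cK_L$ is then the tensor product of the stalk in Corollary \ref{stalk} with complexes in non-negative degrees, which come from the factors $\cB_j$ with $j\neq i$. Since $\pi_*(V_i\otimes L)$ is $d$-deep, the corollary applies with $h_1$ in place of $h$. So $\alpha_d^*\cK$ lies in degrees greater than $h$. As $d-c\geq h$, Lemma \ref{lefschetz} gives $H^j(J;\cK)=0$ for $j\leq h$.

It follows that the restriction map $H^j(Z^\circ_S)\to H^j(Z^\circ_s)$ is an isomorphism for $j\leq h$. This map commutes with Frobenius. By Poincar\'e duality, the Frobenius module $H^j_c(Z^\circ_s)$ is independent of $s$ for $j>2D-h$.

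Finally, apply Proposition \ref{smooth} with a large constant multiple of $h$. It shows that the complement of $Z^\circ_s$ in the full fiber of $\varpi$ has dimension at most $D-h$. Adding it back does not change $H^j_c$ for $j>2D-h$.
\end{proof}

\section{Equidistribution and mixing}

In this section, we deduce Theorem \ref{main} and its corollaries. We use the following bound of Wan--Zhang \cite[Section 1.1]{WZ}, which refines bounds of Katz. A closed subvariety of $\mathbb{A}^M$ defined by any number of equations of degree at most $\delta$ has compactly supported Betti numbers summing to less than $3(24\delta+12)^M$.

\begin{lemma}\label{betti}
Suppose that $\tau\geq b$ and that the $E_i$ have size $O(g)$. Then $\sum_j\dim H^j_c(Z_\bE)\leq2^{O(g)}$.
\end{lemma}

\begin{proof}
Let $V=\bigoplus V_i$, $E=\bigoplus E_i$ and $\mathcal{R}=\pi_*\sEnd(V)$. Let $Z'$ be the scheme of homomorphisms of $\cO_X$-algebras $\mathcal{R}\to\sEnd(E)$ that take the projector onto $V_i$ to the projector onto $E_i$ for each $i$. By Morita equivalence, such a module structure identifies each $E_i$ with $\pi_*(V_i\otimes L)$ for a single line bundle $L$ on $C$. Comparing determinants shows that $\Nm(L)^{m_1}$ is trivial. Since $p\nmid m_1$, the condition that $\Nm(L)$ be trivial is open and closed. So $Z_\bE$ is a $\Gm$-torsor over an open and closed subscheme of $Z'$.

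The scheme $Z'$ is cut out of the vector space $\Hom(\mathcal{R},\sEnd E)$ by equations of degree at most two. The $V_i$ are stable and have slopes $O(g)$ by \eqref{slopes}, so $\sEnd(V)$ has size $O(g)$ on $C$. By adjunction, line subbundles of $\mathcal{R}$ have degree at most $O(g)$. Since $\deg\mathcal{R}=O(g)$, the bundle $\mathcal{R}$ has size $O(g)$. Hence the vector space has dimension $O(g)$, and the bound of Wan--Zhang applies.
\end{proof}

The following estimate holds for all $q$ and $\tau$.

\begin{proposition}\label{allq}
There is a constant $A$ such that $\sum_\bE|\nu_P(\bE)-\nu_\cB(\bE)|\leq A^gq^{Ab-\tau/A}$.
\end{proposition}

\begin{proof}
Let $h=\lfloor\tau/A_1\rfloor$, where $A_1$ is the constant of Theorem \ref{stability}. The sum is at most $2$, so we may assume that $h\geq b$. Call a quantity \emph{negligible} if its absolute value is at most $2^{O(g)}q^{O(b)-h/N}$. By the Weil bounds,
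$$|P(\Fq)|\geq|J(\Fq)|/|\Pic^0_X(\Fq)|\geq2^{-O(g)}q^{g-O(b)}.$$
We also have
\begin{equation}\label{count}
\nu_P(\bE)=\frac{|Z_\bE(\Fq)|}{|P(\Fq)|\,|\Aut\bE|}.
\end{equation}

We first check that the set $\{\lambda>h\}$ has negligible mass for both measures. For $\nu_\cB$, this is Lemma \ref{bun}(b). Let $\bE$ be in the support of $\nu_P$, with $\lambda(\bE)>h$. By Lemma \ref{unstable}, its members have size $O(g)$, and
$$\dim Z_\bE\leq\dim\Aut\bE+g-h/N+O(b).$$
The group $\Aut\bE$ is the unit group of a finite algebra with at most $N$ orthogonal idempotents, so $|\Aut\bE|\geq2^{-N}q^{\dim\Aut\bE}$. By Deligne \cite{Weil2}, the eigenvalues of Frobenius on $H^j_c$ have absolute value at most $q^{j/2}$. The trace formula, Lemma \ref{betti} and \eqref{count} now show that $\nu_P(\bE)$ is negligible. By Lemma \ref{bun}(c), there are only $(g+1)^{O(1)}q^{O(b)}$ such $\bE$.

Next let $\bE$ and $\bE'$ have $\lambda\leq h$. By Theorem \ref{stability}, the terms of degree greater than $2D-h$ in their trace formulas agree. Hence
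$$\big||Z_\bE(\Fq)|-|Z_{\bE'}(\Fq)|\big|\leq2^{O(g)}q^{D-h/2}.$$
By \eqref{count} and Lemma \ref{bun}(b), the ratio $\nu_P(\bE)/\nu_\cB(\bE)$ is constant on $\{\lambda\leq h\}$ up to a negligible error. Both measures give this set mass $1$ up to a negligible error. We may assume that these errors are less than $1/2$, since otherwise the proposition is trivial. The constant is then $1$ up to a negligible error, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be as in Proposition \ref{allq}. If $\tau\geq\epsilon g$ and $q\geq A^{2A/\epsilon}$, then $A^g\leq q^{\tau/2A}$. The theorem follows with the constant $2A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixing}]
The only structure of type (i) has $C'=C$. There are none of type (ii), and none of type (iii) with $i=j$. Suppose that there is one of type (iii) with $i\neq j$ and parameter $t$, involving a line bundle $M$ over $k$. Any line bundle $M'$ over $\Fq$ of degree $\deg M+g_X$ receives a nonzero map from $M$. So $V_j\otimes V_i^{-1}\otimes\pi^*M'$ has a nonzero section over $k$, and hence over $\Fq$. This shows that $\epsilon g\leq t+ng_X$. Thus $\tau\geq\min(g,\epsilon g-ng_X)$, and Theorem \ref{main} applies once $g$ is large.
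\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
We allow $c>0$ to decrease from line to line. Let $L$ be uniformly distributed in $P(\Fq)$. The expectation of $\sum_E(\nu_L(E)-\nu_\cB(E))^2$ is
\begin{equation}\label{variance}
\frac{1}{|\Gamma|}\sum_{M\in\Gamma}\mathrm{Prob}\big(\varpi(L)\cong\varpi(L\otimes M)\big)-2\sum_E\nu_P(E)\nu_\cB(E)+\sum_E\nu_\cB(E)^2.
\end{equation}
If $\|M\|$ and $\|M^{-1}\|$ are at least $\epsilon g/2$, then Corollary \ref{mixing} with $r=2$ shows that the probability differs from $\sum_E\nu_\cB(E)^2$ by $\ll q^{-cg}$. The Weil bounds for $\zeta_C$ show that $C$ has at most $(j+1)4^gq^j$ effective divisors of degree $j$. So the number of remaining $M$ is $\ll g^24^gq^{\epsilon g/2}$, which is $\ll q^{-cg}|\Gamma|$ for $q$ large. Together with Corollary \ref{mixing} for $r=1$, this shows that \eqref{variance} is $\ll q^{-cg}$.

By Lemmas \ref{unstable} and \ref{bun}(c), the support of $\nu_P$ has $\ll g^{O(1)}$ elements. It contains the support of every $\nu_L$, and its complement has $\nu_\cB$-mass $\ll q^{-cg}$. The Cauchy--Schwarz inequality completes the proof.
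\end{proof}

\end{document}
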